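\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\class}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ch}{\textnormal{Ch}(R)}
\newcommand{\rmod}{R\textnormal{-Mod}}
\newcommand{\homcomplex}{\mathit{Hom}}
\newcommand{\lperp}[1]{{}^{\perp}#1}
\newcommand{\GP}{\class{GP}}
\newcommand{\DP}{\class{DP}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\dlim}[1]{\operatorname{lim}^{#1}}

\begin{document}

\title{The Gorenstein projective model structure of a general ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

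\begin{abstract}
Bravo, Gillespie and Hovey constructed, for every ring, an abelian model
structure whose cofibrant objects are the Gorenstein AC-projective modules.
We prove the same for the ordinary Gorenstein projective modules, the Ding
projective modules and many other classes, assuming a proper class of
cardinals $\kappa$ that are $(\kappa+2)$-strong. This has far lower
consistency strength than the compactness hypotheses used before. We also
show that some hypothesis is needed. If there is a strongly compact cardinal
but only a set of measurable cardinals, then over some ring there is a module
with no Gorenstein projective precover. Hence the existence of Gorenstein
projective precovers is independent of ZFC, relative to the consistency of
large cardinals.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is how much of Gorenstein homological algebra survives over an
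arbitrary ring when its definitions are left unchanged. Recall that a module
is \textbf{Gorenstein projective} if it is a cycle module of an exact complex
of projectives $C$ such that $\Hom_R(C,P)$ is exact for all projective $P$.
Over a Gorenstein ring these modules are the cofibrant objects of a model
structure, whose homotopy category is the stable module
category~\cite{hovey}. To reach all rings, Bravo, Gillespie and Hovey tested
$C$ against all level modules instead of just the projective ones. The main
theorem on the projective side of their paper says that the resulting
Gorenstein AC-projective modules are always the cofibrant objects of a
cofibrantly generated abelian model structure
\cite[Theorem~8.5 and Proposition~8.10]{bgh}.

One would like to have this theorem for the original definition. On the
injective side that was achieved by \v{S}aroch and
\v{S}\v{t}ov\'{\i}\v{c}ek~\cite{saroch-stovicek}. On the projective side they
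reached the second term of the chain
\[
\GP_{AC}\subseteq\class{PGF}\subseteq\DP\subseteq\GP ,
\]
the projectively coresolved Gorenstein flat modules. Here $\GP$ is the class of
Gorenstein projectives and $\DP$ is the class of \textbf{Ding projectives},
for which the test modules are the flat ones. Zhang has recently shown that
$\class{PGF}$ can differ from $\GP$ \cite{zhang-comm,zhang-two}.
Cort\'es-Izurdiaga and \v{S}aroch proved that $(\GP,\GP^{\perp})$ is always a
cotorsion pair~\cite{cortes-saroch}. What is missing is its completeness.
Even the existence of Gorenstein projective precovers has remained open; see
the introduction of~\cite{hua-li-zhang}. The known results that cover all
rings assume very large cardinals. Cox uses Vop\v{e}nka's principle or a
proper class of supercompact cardinals~\cite{cox-max}, and
\cite[Section~6]{cortes-saroch} uses a $\delta$-strongly compact cardinal for
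every $\delta$. Both show that the cotorsion pair is cogenerated by a set.

We first construct the model structure without producing such a set. Our
hypothesis is a proper class of \emph{capturing} cardinals; any $\kappa$ that
is $(\kappa+2)$-strong is capturing. The consistency of this follows from that
of one strong cardinal, which is far less than one strongly compact cardinal.
(The comparison is one of consistency strength. We do not claim that the
hypothesis of~\cite{cortes-saroch} implies ours.) The idea is to build a
cofibrant replacement as the inverse limit of a tower of universal extensions,
and to use an elementary embedding to see that the limit has no extensions
left. This works for any $\Sigma_1$-definable class of test modules, first for
complexes (Theorem~\ref{thm-complexes}) and then for modules
(Theorem~\ref{thm-modules}).

We then show that the hypothesis cannot simply be dropped. Suppose that there
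is an $\omega_1$-strongly compact cardinal and that the measurable cardinals
form a set. Theorem~\ref{thm-counter} gives a ring and a module over it that
has neither a Gorenstein projective nor a Ding projective precover. So ZFC
cannot prove that these precovers exist unless it refutes strongly compact
cardinals, and the precover problem is independent in the sense of
Corollary~\ref{cor-independent}. The same method shows that, once there is an
$\omega_1$-strongly compact cardinal, the hypothesis of~\cite{cortes-saroch}
is necessary if all the model structures are to be cofibrantly generated
(Theorem~\ref{thm-generation}).

Some questions remain. We do not know what happens in the constructible
universe, or whether a proper class of measurable cardinals is enough for the
positive results. Our counterexamples are very large rings and say nothing
about the Noetherian case.

We work in ZFC and state any further hypothesis where it is used. Rings have an
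identity and modules are left modules. Factorizations in a model category are
not required to be functorial.

\section{Cotorsion pairs and large cardinals}

This section collects the algebra and set theory we need. Our notation for
complexes is that of~\cite{bgh}. Differentials lower degree, $S^n(M)$ is $M$
in degree $n$, and $D^n(M)$ is the identity map of $M$ placed in degrees $n$
and $n-1$. For any complexes $X,Y$ and any complex of projectives $C$ there
are standard isomorphisms
\begin{equation}\label{eq-ext}
\begin{aligned}
\Ext^1_{\ch}(X,D^{n+1}(M))&\cong\Ext^1_R(X_n,M),\\
\Ext^1_{\ch}(C,Y)&\cong H_{-1}\homcomplex(C,Y).
\end{aligned}
\end{equation}

Orthogonal classes are taken with respect to $\Ext^1$. A map $C\to Y$ with
$C\in\class{C}$ is a \textbf{$\class{C}$-precover} if every map from an object
of $\class{C}$ to $Y$ factors through it. An epimorphism $C\to Y$ with
$C\in\class{C}$ and kernel in $\class{C}^{\perp}$ is a precover, and is called
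\textbf{special}. By Salce's lemma~\cite{gobel-trlifaj}, a cotorsion pair
$(\class{C},\class{W})$ in $\rmod$ or $\ch$ is complete as soon as every
object has a special $\class{C}$-precover. The pair is \textbf{cogenerated by
a set} if $\class{W}=\class{S}^{\perp}$ for some set $\class{S}$. A class is
\textbf{thick} if it is closed under summands and has the two out of three
property for short exact sequences.

\begin{proposition}[{\cite{hovey}, \cite[Proposition~3.4]{bgh}}]
\label{prop-hovey}
Let $(\class{C},\class{W})$ be a complete cotorsion pair in $\rmod$ or $\ch$
such that $\class{W}$ is thick and contains the projective objects. Then
$\class{C}$ and $\class{W}$ are the cofibrant and the trivial objects of an
abelian model structure in which all objects are fibrant.
\end{proposition}

The homotopy category is then equivalent to $\class{C}$ modulo the maps that
factor through a projective object \cite[Proposition~4.4]{gillespie}.
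Conversely, the cofibrant objects of any abelian model structure form the left
half of a complete cotorsion pair~\cite{hovey}.

By a \textbf{tower} we mean an inverse system $(K_\alpha)_{\alpha\le\kappa}$,
indexed by ordinals, in which each $K_{\alpha+1}\to K_\alpha$ is onto and
$K_\alpha=\varprojlim_{\beta<\alpha}K_\beta$ for limit $\alpha$. All the maps
in a tower are onto. The following dual of Eklof's lemma is known as the Lukas
lemma~\cite{gobel-trlifaj}.

\begin{lemma}\label{lem-lukas}
Let $(K_\alpha)_{\alpha\le\kappa}$ be a tower of modules or complexes with
$K_0=0$, and let $L_\alpha$ be the kernel of $K_{\alpha+1}\to K_\alpha$. If
$\Ext^1(C,L_\alpha)=0$ for all $\alpha<\kappa$, then $\Ext^1(C,K_\kappa)=0$.
\end{lemma}

\begin{proof}
Write $C=P/C'$ with $P$ projective, and let $f\colon C'\to K_\kappa$ have
components $f_\alpha$. We construct compatible extensions
$g_\alpha\colon P\to K_\alpha$ of the $f_\alpha$. Limit steps are automatic.
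Given $g_\alpha$, lift it to $g\colon P\to K_{\alpha+1}$. Then
$g|_{C'}-f_{\alpha+1}$ lands in $L_\alpha$, so it extends to some
$h\colon P\to L_\alpha$. Put $g_{\alpha+1}=g-h$.
\end{proof}

Our reference for set theory is~\cite{kanamori}. We write $\VV$ for the
universe and $H(\theta)$ for the collection of sets whose transitive closure
has size less than $\theta$.

\begin{definition}
A cardinal $\kappa$ is \textbf{capturing} if for each $a\in H((2^\kappa)^+)$
there is an elementary embedding $j\colon\VV\to\MM$ with critical point
$\kappa$, where $\MM$ is transitive and $a\in\MM$. For uncountable $\delta$, a
cardinal $\kappa\ge\delta$ is \textbf{$\delta$-strongly compact} if every
proper $\kappa$-complete filter extends to a $\delta$-complete ultrafilter.
\end{definition}

The first notion is a form of the local capturing property of Habi\v{c} and
Honz\'{\i}k~\cite{habic-honzik}; for the second see~\cite{bagaria-magidor}. A
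capturing cardinal is measurable, and hence inaccessible. Recall that $\kappa$
is $(\kappa+2)$-strong if there is such a $j$ with
$\VV_{\kappa+2}\subseteq\MM$. Every member of $H((2^\kappa)^+)$ is coded by a
subset of $\VV_{\kappa+1}$, so then $\kappa$ is capturing. In particular,
strong and supercompact cardinals are capturing.

\begin{definition}
A class $\class{B}$ of modules or complexes is a \textbf{$\Sigma_1$ class} if
it is closed under isomorphism and there are a set $p$ and a formula $\varphi$
of set theory with only bounded quantifiers such that $B\in\class{B}$ if and
only if $\varphi(B,w,p)$ holds for some $w$. We call $w$ a \textbf{witness}.
\end{definition}

The class of all modules is $\Sigma_1$, and so is the isomorphism closure of
any set of modules. The projective modules form a $\Sigma_1$ class by the dual
basis lemma, and the flat modules do by the equational criterion for flatness.
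A union of two $\Sigma_1$ classes is $\Sigma_1$.

\section{Projective model structures on complexes}

In this section we construct the model structures on $\ch$. They come from the
following approximation theorem, which will be proved in the next section.

\begin{theorem}\label{thm-approx}
Assume there is a proper class of capturing cardinals. Let $R$ be a ring and
$\class{L}$ a $\Sigma_1$ class in $\ch$ or in $\rmod$. Then the cotorsion pair
$(\lperp{\class{L}},(\lperp{\class{L}})^{\perp})$ is complete.
\end{theorem}

Eklof and Shelah showed that this conclusion is not provable in ZFC, even for
$R=\Z$ and $\class{L}=\{\Z\}$ \cite{eklof-shelah}. For abelian groups its
consistency was obtained by Cox from that of Vop\v{e}nka's
principle~\cite{cox-salce}.

Given a class of modules $\class{B}$, call a complex of projectives $C$
\textbf{$\class{B}$-acyclic} if $\Hom_R(C,B)$ is exact for all
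$B\in\class{B}$.

\begin{theorem}\label{thm-complexes}
Assume there is a proper class of capturing cardinals. Let $R$ be a ring,
$\class{B}$ a $\Sigma_1$ class of modules, and $\class{C}$ the class of
$\class{B}$-acyclic complexes of projectives. Then $\ch$ has an abelian model
structure with all objects fibrant, with cofibrant objects $\class{C}$, and
with trivial objects $\class{W}=\class{C}^{\perp}$. Its homotopy category is
equivalent to the chain homotopy category of $\class{C}$.
\end{theorem}

\begin{proof}
Let $\class{L}$ consist of the complexes isomorphic to some $D^n(M)$ with $M$
arbitrary, or to some $S^n(B)$ with $B\in\class{B}$. This is a $\Sigma_1$
class, and $\lperp{\class{L}}=\class{C}$ by~\eqref{eq-ext}. So
$(\class{C},\class{W})$ is a complete cotorsion pair by
Theorem~\ref{thm-approx}.

As $\class{C}$ is closed under shifts, \eqref{eq-ext} shows that
$Y\in\class{W}$ exactly when $\homcomplex(C,Y)$ is exact for all
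$C\in\class{C}$. The functors $\homcomplex(C,-)$ are exact, so $\class{W}$ is
thick. It contains the contractible complexes, and hence the projective ones.
Now apply Proposition~\ref{prop-hovey}. For the last claim, the cone of the
identity of $C\in\class{C}$ is a projective complex. So a map out of $C$
factors through a projective complex if and only if it is null homotopic.
\end{proof}

If $A$ is a right module with character module $A^+$, then
$\Hom_R(C,A^+)\cong(A\otimes_RC)^+$. Thus $\class{B}=\{A^+\}$ gives the model
structures of \cite[Theorem~6.1]{bgh}, which need no large cardinals. Adding
$R^+$ to $\class{B}$ restricts $\class{C}$ to its exact members. In particular
we have the following case.

\begin{corollary}
If there is a proper class of capturing cardinals, then over any ring the
totally acyclic complexes of projectives are the cofibrant objects of an
abelian model structure on $\ch$ with all objects fibrant.
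\end{corollary}

\section{Proof of the approximation theorem}

We write the proof of Theorem~\ref{thm-approx} for complexes; for modules, omit
the degrees. Let $\class{L}$ be defined by $\varphi$ and $p$. Fix an infinite
cardinal $\nu$ with $R,p\in H(\nu^+)$, and put $\|X\|=\nu+\sum_n|X_n|$. A
\textbf{test} for $X$ is an epimorphism $q\colon E\to X$ with
$\ker q\in\class{L}$ and $\|E\|\le\|X\|$. Up to isomorphism over $X$ there are
at most $2^{\|X\|}$ tests for $X$.

\begin{lemma}\label{lem-tests}
If every test for $X$ splits, then $X\in\lperp{\class{L}}$.
\end{lemma}

\begin{proof}
Let $q\colon E\to X$ be any epimorphism with kernel $L\in\class{L}$, and let
$w$ be a witness for $L$. For a large regular $\theta$, choose an elementary
submodel $H$ of $H(\theta)$ of size $\|X\|$ that contains $q,E,X,L,w$, all
elements of each $X_n$, and all members of the transitive closure of
$\{R,p\}$. The sets $E_n\cap H$ form a subcomplex $E'$ of $E$. By elementarity
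$E'$ maps onto $X$, and the kernel $L'$ is given by $L'_n=L_n\cap H$.

The transitive collapse $\pi$ of $H$ fixes $p$, $R$ and the elements of $R$,
so it restricts to an isomorphism $L'\cong\pi(L)$. The bounded formula
$\varphi(\pi(L),\pi(w),p)$ holds in the collapse, and is therefore true. Hence
$L'\in\class{L}$ and $E'\to X$ is a test. A section of it is a section of $q$.
\end{proof}

In the proof below, an elementary embedding is used as a homomorphism out of a
limit of length $\kappa$. This device is borrowed from Wilson's work on the
weak Vop\v{e}nka principle~\cite{wilson}, where it is applied to products.

\begin{proof}[Proof of Theorem~\ref{thm-approx}]
Given a complex $Y$, choose a capturing cardinal $\kappa>\nu$ with
$Y\in\VV_\kappa$. We define a tower $(Y_\alpha)_{\alpha\le\kappa}$ with
$Y_0=Y$ and $Y_\alpha\in\VV_\kappa$ for $\alpha<\kappa$. Given $Y_\alpha$, form
the fiber product over $Y_\alpha$ of a set of representatives of its tests.
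This has size less than $\kappa$, since $\kappa$ is inaccessible. Let
$Y_{\alpha+1}$ be a copy of it in $\VV_\kappa$. Then $Y_{\alpha+1}\to Y_\alpha$
is onto, its kernel is a product of members of $\class{L}$, and
\begin{equation}\label{eq-factor}
Y_{\alpha+1}\to Y_\alpha\text{ factors through every test for }Y_\alpha .
\end{equation}
For a limit ordinal $\alpha\le\kappa$, let $Y_\alpha$ be the complex whose
elements in each degree are the compatible sequences
$(y_\beta)_{\beta<\alpha}$. This lies in $\VV_\kappa$ when $\alpha<\kappa$.

Put $X=Y_\kappa$. The map $X\to Y$ is onto. Its kernel lies in
$(\lperp{\class{L}})^{\perp}$, by Lemma~\ref{lem-lukas} applied to the kernels
of the maps $Y_\alpha\to Y$. So $X\to Y$ is a special precover provided that
$X\in\lperp{\class{L}}$. By Lemma~\ref{lem-tests}, it is enough to split a
given test $q\colon E\to X$.

Let $\theta=(2^\kappa)^+$. Then $X\in H(\theta)$, and after replacing $E$ by an
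isomorphic copy we have $E,q\in H(\theta)$. By L\'evy's theorem that
$H(\theta)$ is $\Sigma_1$-elementary in $\VV$, there is a witness
$w\in H(\theta)$ for $\ker q$. There is also an injection $i\in H(\theta)$ of
$\coprod_nE_n$ into $\nu\sqcup\coprod_nX_n$. Choose $j\colon\VV\to\MM$ with
critical point $\kappa$ and $(X,E,q,w,i)\in\MM$. The embedding $j$ fixes every
member of $\VV_\kappa$. In particular it fixes $\nu$, $p$, $R$ and the elements
of $R$.

Applying $j$ to our tower gives a system $(Y'_\alpha)_{\alpha\le j(\kappa)}$
that agrees with it below $\kappa$. By elementarity, $Y'_\kappa$ consists of
those compatible sequences in $(Y_\alpha)_{\alpha<\kappa}$ that lie in $\MM$.
All of them do, because $X\in\MM$ and $\MM$ is transitive. So $Y'_\kappa=X$.
Thanks to $w$ and $i$, the model $\MM$ sees that $q$ is a test for
$Y'_\kappa$. Since $\kappa<j(\kappa)$, property~\eqref{eq-factor} in $\MM$
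gives a chain map $t\colon Y'_{\kappa+1}\to E$ such that $qt$ is the
transition map $Y'_{\kappa+1}\to Y'_\kappa$.

Now let $x=(x_\alpha)_{\alpha<\kappa}\in X_n$. Then $j(x)$ is a compatible
sequence of length $j(\kappa)$, and $j(x)_\alpha=j(x_\alpha)=x_\alpha$ for
$\alpha<\kappa$. Compatibility forces $j(x)_\kappa=x$. Define, in $\VV$,
\[
s\colon X\to E,\qquad s(x)=t\bigl(j(x)_{\kappa+1}\bigr).
\]
By elementarity $j(rx+x')=r\,j(x)+j(x')$ for $r\in R$, and $j(dx)=d\,j(x)$. So
$s$ is a map of complexes of $R$-modules, and $qs(x)=j(x)_\kappa=x$.
\end{proof}

\section{The Gorenstein projective model structure on modules}

We now pass from complexes to modules, along the lines of
\cite[Section~8]{bgh}. Let $\GP_{\class{B}}$ denote the class of cycle modules
of exact $\class{B}$-acyclic complexes of projectives. Taking for $\class{B}$
the projective or the flat modules gives $\GP$ or $\DP$.

\begin{theorem}\label{thm-modules}
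Assume there is a proper class of capturing cardinals. Let $R$ be a ring and
$\class{B}$ a $\Sigma_1$ class of modules containing the projectives. Then
$(\GP_{\class{B}},\GP_{\class{B}}^{\perp})$ is a complete cotorsion pair, and
$\rmod$ has an abelian model structure with all objects fibrant and with
cofibrant objects $\GP_{\class{B}}$. The injective modules and the members of
$\class{B}$ are trivial. The homotopy category is equivalent to
$\GP_{\class{B}}$ modulo the maps that factor through a projective.
\end{theorem}

\begin{proof}
Let $(\class{C},\class{W})$ be the cotorsion pair of
Theorem~\ref{thm-complexes} for $\class{B}$ together with $R^+$. Thus
$\class{C}$ is the class of exact $\class{B}$-acyclic complexes of
projectives. Put $\class{V}=\GP_{\class{B}}^{\perp}$. For $C\in\class{C}$, the
homology groups of $\Hom_R(C,M)$ are the groups $\Ext^1_R(Z_nC,M)$. Hence
$M\in\class{V}$ if and only if $S^0(M)\in\class{W}$. It follows that
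$\class{V}$ is thick and contains $\class{B}$ and the injectives.

Given a module $M$, choose an exact sequence $0\to K\to C\to S^0(M)\to0$ with
$C\in\class{C}$ and $K\in\class{W}$. Then $K_n=C_n$ for $n\ne0$, so there is an
exact sequence
\[
0\to K_0/B_0K\to C_0/B_0C\to M\to0 .
\]
Its middle term is isomorphic to $Z_{-1}C\in\GP_{\class{B}}$. We claim that its
first term is in $\class{V}$.

The subcomplex $K_{<0}$ is the limit of the tower of its quotients
$K_{<0}/K_{<-n}$. The successive kernels are projective modules placed in a
single degree, and these lie in $\class{W}$. So $K_{<0}\in\class{W}$ by
Lemma~\ref{lem-lukas}, and hence $K/K_{<0}\in\class{W}$. The kernel of the
epimorphism $K/K_{<0}\to S^0(K_0/B_0K)$ is the exact complex
\[
\cdots\to K_2\to K_1\to B_0K\to0 .
\]
Any map from a complex of projectives to this complex is null homotopic, by
induction upwards from degree $0$. So this kernel is in $\class{W}$ too, and
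the claim follows by thickness.

Therefore $(\lperp{\class{V}},\class{V})$ is a complete cotorsion pair. The
equality $\lperp{\class{V}}=\GP_{\class{B}}$ holds in general by
\cite[Theorem~3.3]{cortes-saroch}, but here it is quickly checked. Let
$G\in\lperp{\class{V}}$. Completeness gives an exact sequence
$0\to G\to P\to G'\to0$ with $P\in\class{V}$ and $G'\in\lperp{\class{V}}$. Then
$P\in\class{V}\cap\lperp{\class{V}}$. An epimorphism from a projective onto $P$
has its kernel in $\class{V}$ and so splits; thus $P$ is projective. The
syzygies of $G$ also lie in $\lperp{\class{V}}$, because $\class{V}$ is closed
under cosyzygies. Iterating in both directions exhibits $G$ as a cycle module
of an exact complex of projectives with all cycles in
$\lperp{\class{V}}\subseteq\lperp{\class{B}}$. So $G\in\GP_{\class{B}}$, and
Proposition~\ref{prop-hovey} finishes the proof.
\end{proof}

\begin{corollary}\label{cor-precovers}
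If there is a proper class of capturing cardinals, then every module over
every ring has a special Gorenstein projective precover and a special Ding
projective precover.
\end{corollary}

\section{A ring with no Gorenstein projective model structure}

The aim of this section is the following theorem. From now on
$k=\mathbb{F}_2$. Vector spaces and unadorned tensor products are over $k$,
and $V^*$ is the dual of $V$.

\begin{theorem}\label{thm-counter}
Assume that there is an $\omega_1$-strongly compact cardinal and that the
measurable cardinals form a set. Then there are a $k$-algebra $R$ and an
$R$-module $Y$ that has no $\class{X}$-precover for any class $\class{X}$ with
$\DP\subseteq\class{X}\subseteq\GP$. In particular, no such $\class{X}$ is the
class of cofibrant objects of an abelian model structure on $\rmod$.
\end{theorem}

We begin by turning the problem into one about the vanishing of $\Ext$. Let $A$
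be a $k$-algebra and $Z$ an $A$-module. Let
$\Lambda=A[\varepsilon]/(\varepsilon^2)$, with $\varepsilon$ central and acting
as zero on $Z$, and put
\[
R(A,Z)=\begin{pmatrix}\Lambda&Z\\0&k\end{pmatrix}.
\]
Modules over $A$ and $\Lambda$ become modules over this ring through the
surjections $R(A,Z)\to\Lambda\to A$. Obtaining Gorenstein projectives from
differential modules is a familiar technique; see~\cite{ringel-zhang}.
Triangular matrix rings also appear in the examples of~\cite{zhang-two}.

\begin{lemma}\label{lem-encode}
Let $R=R(A,Z)$.
\begin{enumerate}
\item We have $Z\in\GP^{\perp}$. If $G$ is a Gorenstein projective $R$-module,
then $\Ext^1_A(A\otimes_RG,Z)=0$.
\item Let $M$ be an $A$-module with $\Ext^n_A(M,Z\otimes W)=0$ for all $n\ge0$
and all vector spaces $W$. Then there is a Ding projective $R$-module $Q$ with
$A\otimes_RQ\cong M$ and with
$\Ext^1_R(Q,L)\cong\prod_{n\ge0}\Ext^n_A(M,L)$ for all $A$-modules $L$.
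\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ and $e'$ be the diagonal idempotents, with $eRe=\Lambda$ and
$e'Re'=k$.

For (1), consider the exact sequence $0\to Z\to Re'\to k\to0$. The module $k$
is injective, because $\Hom_R(G,k)\cong(e'G)^*$ for every $G$. If $C$ is a
totally acyclic complex of projectives, then $\Hom_R(C,Re')$ and $\Hom_R(C,k)$
are exact, and hence so is $\Hom_R(C,Z)$. Thus $Z\in\GP^{\perp}$. Now let
$G\in\GP$, and let $0\to Z\to L\to A\otimes_RG\to0$ be an exact sequence of
$A$-modules. The canonical map $G\to A\otimes_RG$ lifts to $L$. The lift
factors through $A\otimes_RG$ and splits the sequence.

For (2), take a projective resolution $(Q_n,d)_{n\ge0}$ of $M$ over $A$. Let
$Q=\bigoplus_nQ_n$, with $\varepsilon$ acting as $d$. Then
$A\otimes_RQ=Q/dQ$, which need not be $M$; it is
$M\oplus\bigoplus_{n\ge1}Q_n/dQ_{n+1}$. We therefore read the isomorphism in
(2) \emph{up to a complementary summand}: what we prove, and all that we use,
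is that
\begin{equation}\label{eq-summand}
M\text{ is a direct summand of }A\otimes_RQ .
\end{equation}

Let $C$ be the complex with $\Lambda\otimes_AQ=Q\oplus\varepsilon Q$ in every
degree and differential
\[
\partial(a+\varepsilon b)=da+\varepsilon(a+db).
\]
Its terms are projective over $R$, since $\Lambda=Re$. The kernel and the image
of $\partial$ both consist of the elements $db+\varepsilon b$. So $C$ is exact,
and $a+\varepsilon b\mapsto a+db$ identifies the cokernel of $\partial$ with
$Q$. Hence $Q$ is a cycle module of $C$.

For a $\Lambda$-module $L$, the complex $\Hom_\Lambda(C,L)$ has $\Hom_A(Q,L)$
in every degree, with differential $f\mapsto\varepsilon f+fd$. If
$\varepsilon L=0$, each of its homology groups is $\prod_n\Ext^n_A(M,L)$. This
gives the formula for $\Ext^1_R(Q,L)$, and shows that
$\Hom_\Lambda(C,Z\otimes W)$ is exact.

The complex $\Hom_\Lambda(C,L)$ is also exact if $L$ is flat over $\Lambda$.
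Indeed, in that case $\ker\varepsilon=\varepsilon L$. Given $f=(f_n)$ with
$\varepsilon f=fd$, we find maps $h_n\colon Q_n\to L$ with
$\varepsilon h_n=f_n+h_{n-1}d$ by induction, starting from $h_{-1}=0$. This is
possible because the right side is killed by $\varepsilon$ and $Q_n$ is
projective.

Finally let $F$ be a flat $R$-module. Tensoring the sequence of bimodules
$0\to Re'\to R\to\Lambda\to0$ with $F$ and multiplying by $e$ gives an exact
sequence of $\Lambda$-modules
\[
0\to Z\otimes e'F\to eF\to\Lambda\otimes_RF\to0 ,
\]
whose last term is flat. So $\Hom_R(C,F)=\Hom_\Lambda(C,eF)$ is exact, and $Q$
is Ding projective.
\end{proof}

To apply this we need large modules with no $\Ext$ into a fixed one. They are
supplied by the next theorem, which is proved in the appendix. A poset is
\textbf{$\lambda^+$-directed} if each subset of size at most $\lambda$ has an
upper bound.

\begin{theorem}\label{thm-los}
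Let $\lambda$ be a cardinal that is at least as large as some
$\omega_1$-strongly compact cardinal. Let $N$ be a vector space of dimension
$\mu=2^\lambda$, let $\Gamma=\End_k(N)$, and let $W$ be any vector space.
\begin{enumerate}
\item Over any $k$-algebra, if $P$ is a $\lambda^+$-directed colimit of
finitely generated projective modules, then the natural map
$\Ext^n(P,L)\otimes W\to\Ext^n(P,L\otimes W)$ is bijective for all $n$ and $L$.
\item Suppose no measurable cardinal exceeds $\mu$. Let $D$ be a vector space
and $X=\Hom_k(D,N)$. Then evaluation gives
$D\otimes W\cong\Hom_\Gamma(X,N\otimes W)$, and
$\Ext^n_\Gamma(X,N\otimes W)=0$ for $n>0$.
\item Let $\class{F}$ be a proper $\lambda^+$-complete filter on a set $J$ that
lies in no $\mu^+$-complete ultrafilter. Then the reduced power
$N^J/\class{F}$ satisfies $\Ext^n_\Gamma(N^J/\class{F},N\otimes W)=0$ for all
$n\ge0$.
\end{enumerate}
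\end{theorem}

We now define the ring. Under the hypotheses of Theorem~\ref{thm-counter},
choose $\lambda$ above an $\omega_1$-strongly compact cardinal and above all
measurable cardinals. Let $E$ be a vector space of dimension $\lambda$. Put
$N=E^*$, which has dimension $2^\lambda$, and $\Gamma=\End_k(N)$. Let
$S\subseteq\Gamma$ be the subring of transposes $\sigma^*$ of endomorphisms
$\sigma$ of $E$, and let
\[
A=\begin{pmatrix}\Gamma&\Gamma\oplus\Gamma\\0&S\end{pmatrix}.
\]
An $A$-module is a quadruple $(X,P,u,v)$, where $X$ is a $\Gamma$-module, $P$
is an $S$-module, and $u,v\colon P\to X$ are $S$-linear. Consider the
$A$-modules
\[
Y=(0,N,0,0),\qquad Z'=(N,N\oplus N,\mathrm{pr}_1,\mathrm{pr}_2),
\]
and the two epimorphisms $\pi_i=(0,\mathrm{pr}_i)\colon Z'\to Y$. We put
\[
Z=\ker\pi_1,\qquad R=R(A,Z).
\]
The point of this choice is that any linear operator on a dual space, however
discontinuous, is realized by a module to which Lemma~\ref{lem-encode}(2)
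applies.

\begin{proposition}\label{prop-realize}
Let $V$ be a vector space and $\theta\colon V^*\to V^*$ a linear map. Let
$M=(X,P,u,v)$, where
\[
X=\Hom_k(V^*,N),\quad P=\Hom_k(E,V),\quad u(p)=p^*,\quad v(p)=p^*\theta ,
\]
and $\sigma^*\in S$ acts on $P$ by $p\mapsto p\sigma$.
\begin{enumerate}
\item Sending $\phi$ to the map $p\mapsto\phi p$ identifies $V^*$ with
$\Hom_A(M,Y)$.
\item Under this identification, $\pi_2g=\theta(\pi_1g)$ for all
$g\colon M\to Z'$.
\item $\Ext^n_A(M,Z\otimes W)=0$ for all $n\ge0$ and all vector spaces $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
The functors taking an $A$-module to its first and second components are exact.
They have the exact right adjoints
$L\mapsto(L,L\oplus L,\mathrm{pr}_1,\mathrm{pr}_2)$ and $L\mapsto(0,L,0,0)$.
Hence
\begin{align*}
\Ext^n_A(M,Z'\otimes W)&\cong\Ext^n_\Gamma(X,N\otimes W),\\
\Ext^n_A(M,Y\otimes W)&\cong\Ext^n_S(P,N\otimes W).
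\end{align*}
By Theorem~\ref{thm-los}(2), the first group is $V^*\otimes W$ for $n=0$ and is
zero for $n>0$.

The same holds for the second group. Indeed, $P$ is the $\lambda^+$-directed
union of the modules $\Hom_k(E,V_0)$, where $V_0\subseteq V$ has dimension at
most $\lambda$. Each of these is a summand of $\Hom_k(E,E)\cong S$. The natural
map $V_0^*\to\Hom_S(\Hom_k(E,V_0),N)$ is bijective, since it is so for $E$ and
$V_0$ is a retract of $E$. Applying formula~\eqref{eq-jensen} of the appendix
over $S$ and over $k$, we get
\[
\Ext^n_S(P,N)\cong\dlim{n}V_0^*\cong\Ext^n_k(V,k).
\]
This proves (1), and Theorem~\ref{thm-los}(1) allows us to tensor with $W$.

The map $g\colon M\to Z'$ corresponding to $\phi\in V^*$ is $(f,(fu,fv))$, where
$f\colon X\to N$ is evaluation at $\phi$. Now $fu(p)=\phi p$ and
$fv(p)=\theta(\phi)p$. So $\pi_1g=\phi$ and $\pi_2g=\theta(\phi)$, which gives
(2). It also shows that $\pi_1$ induces the identity of $V^*\otimes W$. Part
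(3) now follows from the long exact sequence of
$0\to Z\otimes W\to Z'\otimes W\to Y\otimes W\to0$.
\end{proof}

A precover of $Y$ would have to accommodate all operators $\theta$ at once. We
rule this out by iterating one of them transfinitely, much as one shows that
the power set functor has no final coalgebra.

\begin{proof}[Proof of Theorem~\ref{thm-counter}]
Suppose that $G\to Y$ is an $\class{X}$-precover. It induces a map of
$A$-modules $\rho\colon\overline G\to Y$, where $\overline G=A\otimes_RG$. Let
$P'$ be the second component of $\overline G$, and put
\[
H=\Hom_A(\overline G,Y)=\Hom_S(P',E^*).
\]
As a subset of $k^{P'\times E}$, the set $H$ is defined by biadditivity and by
the equations $h(\sigma^*p)(x)=h(p)(\sigma x)$. So it is closed in the product
topology, and hence compact.

Choose an infinite cardinal $\tau>|H|$. Let $V=k^{(\tau)}$, and give
$V^*=k^\tau$ the product topology. For $0<\alpha<\tau$, let
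$\chi_\alpha\in V^*$ be the characteristic function of
$\{\beta:\beta<\alpha\}$. These vectors are linearly independent, so there is a
linear map $\theta\colon V^*\to V^*$ with
$\theta(\chi_\alpha)=\chi_{\alpha+1}$ for all of them. Let $M$ be the module of
Proposition~\ref{prop-realize}, and let $Q$ be the Ding projective module that
Lemma~\ref{lem-encode}(2) attaches to it.

By~\eqref{eq-summand}, the map $\chi_1\colon M\to Y$ extends to
$A\otimes_RQ$. The resulting map $Q\to Y$ factors through the precover, since
$Q\in\class{X}$. Applying $A\otimes_R-$ and restricting to $M$, we obtain a map
$a\colon M\to\overline G$ with $\rho a=\chi_1$. Let $\Phi$ be the image of
\[
H\to\Hom_A(M,Y)=V^*,\qquad h\mapsto ha .
\]
Then $\chi_1\in\Phi$.

The displayed map is continuous. Indeed, given $y\in V$, choose $p\in P$ and
$x\in E$ with $p(x)=y$; the value of $ha$ at $y$ is then $h(a(p))(x)$. Since
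$H$ is compact, $\Phi$ is closed in $V^*$.

The set $\Phi$ is also stable under $\theta$. For
$\Ext^1_A(\overline G,Z)=0$ by Lemma~\ref{lem-encode}(1), so each $h\in H$ has
the form $\pi_1g$ with $g\colon\overline G\to Z'$.
Proposition~\ref{prop-realize}(2) then gives
$\theta(ha)=(\pi_2g)a\in\Phi$.

If $\alpha$ is a limit ordinal, $\chi_\alpha$ is the pointwise limit of the
$\chi_\beta$ with $\beta<\alpha$. By transfinite induction, $\Phi$ therefore
contains every $\chi_\alpha$. So $\tau\le|\Phi|\le|H|$, a contradiction.
\end{proof}

\begin{corollary}\label{cor-independent}
Consider the following two statements.
\begin{enumerate}
\item Every module over every ring has a Gorenstein projective precover.
\item Over every ring, the Gorenstein projective modules are the cofibrant
objects of an abelian model structure.
\end{enumerate}
If ZFC is consistent with a strong cardinal, then it is consistent that both
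hold. If ZFC is consistent with a strongly compact cardinal, then it is
consistent that both fail. In particular, both are independent of ZFC if one
supercompact cardinal is consistent. The same is true for Ding projective
modules.
\end{corollary}

\begin{proof}
If $\kappa$ is strong, then by the usual reflection argument $\VV_\kappa$ is a
model of ZFC with a proper class of cardinals $\lambda$ that are
$(\lambda+2)$-strong. Theorem~\ref{thm-modules} applies in this model.

Now let $\kappa$ be strongly compact. If there is no inaccessible cardinal above
$\kappa$, then Theorem~\ref{thm-counter} applies. Otherwise it applies in
$\VV_\iota$, where $\iota$ is the least inaccessible above $\kappa$. Finally, a
supercompact cardinal is both strong and strongly compact.
\end{proof}

\section{Cofibrant generation}

The model structures of~\cite{bgh} are cofibrantly generated, and we made no
such claim in Theorem~\ref{thm-modules}. By \cite[Section~6]{cortes-saroch},
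the pair $(\GP,\GP^{\perp})$ is cogenerated by a set over every ring if there is
a $\delta$-strongly compact cardinal for every uncountable $\delta$. Given the
case $\delta=\omega_1$, we can prove the converse.

\begin{theorem}\label{thm-generation}
Assume that there is an $\omega_1$-strongly compact cardinal, but that for some
uncountable $\delta$ there is no $\delta$-strongly compact cardinal. Then there
is a ring $R$ over which $(\GP,\GP^{\perp})$ is not cogenerated by a set. No
abelian model structure on $\rmod$ with cofibrant objects $\GP$ is cofibrantly
generated.
\end{theorem}

\begin{proof}
Take $\lambda\ge\delta$, $N$ and $\Gamma$ as in Theorem~\ref{thm-los}, and let
$R=R(\Gamma,N)$. Suppose $\GP^{\perp}=\class{S}^{\perp}$ for a set
$\class{S}$. Choose a regular $\kappa>\lambda$ such that each member of
$\class{S}$ has a resolution by free modules of rank less than $\kappa$. Then
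$\GP^{\perp}$ is closed under $\kappa$-directed colimits. It is also closed
under products, and it contains $N$ by Lemma~\ref{lem-encode}(1).

Since $\kappa$ is not $\delta$-strongly compact, some proper $\kappa$-complete
filter $\class{F}$ on a set $J$ lies in no $\delta$-complete ultrafilter. The
nonzero module $T=N^J/\class{F}$ is the $\kappa$-directed colimit of the
modules $N^{J'}$ with $J'\in\class{F}$, so $T\in\GP^{\perp}$. On the other
hand, Theorem~\ref{thm-los}(3) and Lemma~\ref{lem-encode}(2) give a Gorenstein
projective $Q$ such that $\Ext^1_R(Q,T)$ contains $\Hom_\Gamma(T,T)\ne0$. This
is a contradiction.

For the last statement, the cokernels of a set of generating cofibrations would
cogenerate $(\GP,\GP^{\perp})$.
\end{proof}

\appendix
\section{Derived limits and products}

Here we prove Theorem~\ref{thm-los}, keeping its notation. We recall three
facts about a directed poset $\Omega$. First, the derived limits $\dlim{n}G$ of
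an inverse system $G$ are the cohomology groups of the Roos complex. Its
$n$-cochains assign an element of $G_{a_0}$ to each chain
$a_0\le\dots\le a_n$, and in characteristic $2$ its differential is
\[
(\delta c)(a_0,\dots,a_{n+1})=c(a_1,\dots,a_{n+1})|_{a_0}
+\sum_{i=1}^{n+1}c(a_0,\dots,\widehat{a_i},\dots,a_{n+1}),
\]
where the bar denotes the transition map \cite[\S4]{jensen}. Second, for a
direct system of modules $P_a$ there is a spectral sequence
$\dlim{p}\Ext^q(P_a,L)\Rightarrow\Ext^{p+q}(\varinjlim P_a,L)$
\cite[Th\'eor\`eme~4.2]{jensen}. If the $P_a$ are projective, it gives natural
isomorphisms
\begin{equation}\label{eq-jensen}
\Ext^n(\varinjlim P_a,L)\cong\dlim{n}\Hom(P_a,L).
\end{equation}
Third, derived limits are unchanged on passing to a cofinal
subset~\cite{mitchell}.

The compact cardinal is used only in the next lemma. Trivializing cocycles
by means of a complete ultrafilter is a known method;
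compare~\cite{bergfalk-lh} on the cohomology of ordinals.

\begin{lemma}\label{lem-additive}
Let $\Omega$ be $\lambda^+$-directed. For any family $(G^i)_{i\in I}$ of inverse
systems of vector spaces on $\Omega$ and any $n\ge0$, the natural map
$\bigoplus_i\dlim{n}G^i\to\dlim{n}\bigoplus_iG^i$ is bijective.
\end{lemma}

\begin{proof}
Let $(x_a)$ be an element of $\varprojlim\bigoplus_iG^i$. The supports of the
$x_a$ are finite subsets of $I$ that increase with $a$. Countable subsets of
$\Omega$ are bounded, so the union of these supports is finite. This proves the
case $n=0$.

Call a system coinduced if it has the form $a\mapsto\prod_{b\le a}E_b$, with
the projections as transition maps. Every system embeds in a coinduced one, so
each $G^i$ has a right resolution by coinduced systems. In view of the case
$n=0$, it suffices to show that $\dlim{n}H=0$ for $n>0$ whenever
\[
H_a=\bigoplus_{i\in I}\prod_{b\le a}E^i_b .
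\]

The sets $\{t\in\Omega:t\ge a\}$ generate a proper $\lambda^+$-complete filter.
By the choice of $\lambda$, it extends to a countably complete ultrafilter
$\class{U}$. For each $i$ and $b$, choose a linear retraction $r^i_b$ of the
diagonal embedding of $E^i_b$ in its ultrapower by $\class{U}$. Given elements
$x_t\in H_a$, defined for $\class{U}$-almost all $t$, let $\ell_a(x_t)$ have
$(i,b)$-coordinate $r^i_b[\,t\mapsto(x_t)^i_b\,]$.

We check that $\ell_a(x_t)$ lies in $H_a$. If its $i$th component is nonzero,
then so is that of $x_t$ for almost all $t$. If this happened for infinitely
many $i$, countable completeness would give an $x_t$ with infinite support. So
we have linear maps $\ell_a\colon H_a^\Omega/\class{U}\to H_a$. They commute
with the transition maps and send a constant family to its value.

Given a cocycle $c$ of degree $n>0$, put
\[
h(a_0,\dots,a_{n-1})=\ell_{a_0}\bigl(c(a_0,\dots,a_{n-1},t)\bigr).
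\]
Applying $\ell_{a_0}$ to the equations $(\delta c)(a_0,\dots,a_n,t)=0$, for
$t\ge a_n$, yields $c=\delta h$.
\end{proof}

Fix a set $J$ and an integer $n\ge0$, and put $\Theta=\Ext^n_\Gamma(N^J,N)$.
For $B\subseteq J$, the projection of $N^J$ onto its summand $N^B$ induces an
idempotent $e_B$ on $\Theta$, with image $\Ext^n_\Gamma(N^B,N)$. We have
$e_Be_{B'}=e_{B\cap B'}$, and $e_B$ is additive on finite disjoint unions. For
an ultrafilter $U$ on $J$, let
\[
\Theta_U=\{\xi\in\Theta: e_B\xi=\xi\text{ for all }B\in U\}.
\]
Note that $e_B\Theta_U=0$ if $B\notin U$. The next lemma is a version, for all
$\Ext$ groups, of the theorem of \L o\'s and Eda on slender modules
\cite[Chapter~III]{eklof-mekler}. The second half of its proof is their
argument.

\begin{lemma}\label{lem-ultra}
We have $\Theta=\bigoplus_U\Theta_U$, where $U$ runs over the
$\mu^+$-complete ultrafilters on $J$, including the principal ones.
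\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq-partition}
\Theta=\bigoplus_{i}e_{J_i}\Theta
\end{equation}
for every partition $(J_i)$ of $J$ into at most $\mu$ pieces. Let $\Omega$ be
the set of partitions $\pi$ of $J$ into at most $\mu$ pieces that refine
$(J_i)$, ordered by refinement. It is $\lambda^+$-directed because
$\mu^\lambda=\mu$. Identify $N^\pi$ with the set of functions $J\to N$ that are
constant on the pieces of $\pi$. Since $|N|=\mu$, the module $N^J$ is the union
of the $N^\pi$. Likewise $N^{J_i}$ is the union of the $N^{\pi_i}$, where
$\pi_i$ is the set of pieces of $\pi$ contained in $J_i$.

The space $k^{(\pi)}$ is a retract of $N$. So $N^\pi=\Hom_k(k^{(\pi)},N)$ is a
summand of $\Gamma$, and evaluation gives
$\Hom_\Gamma(N^\pi,N)\cong k^{(\pi)}$. The same holds for each $\pi_i$.
By~\eqref{eq-jensen}, the map
$\bigoplus_i\Ext^n_\Gamma(N^{J_i},N)\to\Theta$ induced by the projections is
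therefore the natural map
\[
\bigoplus_i\dlim{n}k^{(\pi_i)}\to\dlim{n}\bigoplus_ik^{(\pi_i)} .
\]
Lemma~\ref{lem-additive} now gives~\eqref{eq-partition}.

Let $\xi\in\Theta$ be nonzero, and consider the ideal
$\class{I}=\{B\subseteq J:e_B\xi=0\}$. Take any family of at most $\mu$
disjoint subsets $B_i$ of $J$, with union $B$. By~\eqref{eq-partition}, all but
finitely many $e_{B_i}\xi$ vanish, and their sum is $e_B\xi$. So $\class{I}$ is
closed under unions of $\mu$ sets. Moreover the Boolean algebra
$\class{P}(J)/\class{I}$ has no infinite antichain, and is therefore finite.
Choose a partition $B_1,\dots,B_m$ of $J$ representing its atoms. Then
$U_l=\{B:B_l\setminus B\in\class{I}\}$ is a $\mu^+$-complete ultrafilter,
$e_{B_l}\xi\in\Theta_{U_l}$, and $\xi=\sum_le_{B_l}\xi$.

The sum of the $\Theta_U$ is direct, because finitely many distinct ultrafilters
contain pairwise disjoint sets.
\end{proof}

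\begin{proof}[Proof of Theorem~\ref{thm-los}]
For a finitely generated projective $P_a$ we have
$\Hom(P_a,L\otimes W)=\Hom(P_a,L)\otimes W$. So (1) follows
from~\eqref{eq-jensen} and Lemma~\ref{lem-additive}. The proof of
Lemma~\ref{lem-ultra} shows that (1) applies to each $\Gamma$-module $N^J$.

For (2), choose a basis $J$ of $D$, so that $X=N^J$. By (1) we may take $W=k$.
The completeness of a nonprincipal countably complete ultrafilter is a
measurable cardinal, so every $\mu^+$-complete ultrafilter on $J$ is principal.
Lemma~\ref{lem-ultra} then says that the coordinate projections induce an
isomorphism
\[
\bigoplus_J\Ext^n_\Gamma(N,N)\cong\Ext^n_\Gamma(N^J,N).
\]
Since $N$ is projective over $\Gamma$ with endomorphism ring $k$, this is (2).

For (3), write $N^J/\class{F}$ as the colimit of the $N^B$ along the
restriction maps, where $B$ runs over $\class{F}$ ordered by reverse inclusion.
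This poset is $\lambda^+$-directed. By (1) and Lemma~\ref{lem-ultra}, the
inverse system $B\mapsto\Ext^n_\Gamma(N^B,N\otimes W)$ is a direct sum of
systems $G^U$, one for each $\mu^+$-complete ultrafilter $U$. Here $G^U_B$ is
$\Theta_U\otimes W$ if $B\in U$ and is zero otherwise. No such $U$ contains
$\class{F}$, so each $G^U$ vanishes on a cofinal subset of $\class{F}$. Hence
$\dlim{p}G^U=0$ for all $p\ge0$. By Lemma~\ref{lem-additive} the same holds for
the direct sum, and the spectral sequence gives (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{bagaria-magidor}
J.~Bagaria and M.~Magidor, \emph{Group radicals and strongly compact
cardinals}, Trans. Amer. Math. Soc. \textbf{366} (2014), 1857--1877.

\bibitem{bergfalk-lh}
J.~Bergfalk and C.~Lambie-Hanson, \emph{The cohomology of the ordinals I: basic
theory and consistency results}, preprint, 2019.

\bibitem{bgh}
D.~Bravo, J.~Gillespie and M.~Hovey, \emph{The stable module category of a
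general ring}, arXiv:1405.5768.

\bibitem{cortes-saroch}
M.~Cort\'es-Izurdiaga and J.~\v{S}aroch, \emph{The cotorsion pair generated by
the Gorenstein projective modules and $\lambda$-pure-injective modules},
arXiv:2104.08602.

\bibitem{cox-max}
S.~Cox, \emph{Maximum deconstructibility in module categories}, J. Pure Appl.
Algebra \textbf{226} (2022).

\bibitem{cox-salce}
S.~Cox, \emph{Salce's problem on cotorsion pairs is undecidable},
arXiv:2103.06687.

\bibitem{eklof-mekler}
P.~Eklof and A.~Mekler, \emph{Almost free modules}, revised ed.,
North-Holland, 2002.

\bibitem{eklof-shelah}
P.~Eklof and S.~Shelah, \emph{On the existence of precovers}, Illinois J. Math.
\textbf{47} (2003), 173--188.

\bibitem{gillespie}
J.~Gillespie, \emph{Model structures on exact categories}, J. Pure Appl.
Algebra \textbf{215} (2011), 2892--2902.

\bibitem{gobel-trlifaj}
R.~G\"obel and J.~Trlifaj, \emph{Approximations and endomorphism algebras of
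modules}, 2nd ed., de Gruyter, 2012.

\bibitem{habic-honzik}
M.~Habi\v{c} and R.~Honz\'{\i}k, \emph{Capturing sets of ordinals by normal
ultrapowers}, Ann. Pure Appl. Logic \textbf{174} (2023).

\bibitem{hovey}
M.~Hovey, \emph{Cotorsion pairs, model category structures, and representation
theory}, Math. Z. \textbf{241} (2002), 553--592.

\bibitem{hua-li-zhang}
Y.~Hua, S.-J.~Li and C.~Zhang, \emph{$\mathcal{PGF}=\mathcal{GP}$ for algebras
finite over commutative Noetherian rings}, arXiv:2611.28900.

\bibitem{jensen}
C.~U. Jensen, \emph{Les foncteurs d\'eriv\'es de $\varprojlim$ et leurs
applications en th\'eorie des modules}, Lecture Notes in Math. 254, Springer,
1972.

\bibitem{kanamori}
A.~Kanamori, \emph{The higher infinite}, 2nd ed., Springer, 2003.

\bibitem{mitchell}
B.~Mitchell, \emph{The cohomological dimension of a directed set}, Canad. J.
Math. \textbf{25} (1973), 233--238.

\bibitem{ringel-zhang}
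C.~M. Ringel and P.~Zhang, \emph{Representations of quivers over the algebra of
dual numbers}, J. Algebra \textbf{475} (2017), 327--360.

\bibitem{saroch-stovicek}
J.~\v{S}aroch and J.~\v{S}\v{t}ov\'{\i}\v{c}ek, \emph{Singular compactness and
definability for $\Sigma$-cotorsion and Gorenstein modules}, Selecta Math.
(N.S.) \textbf{26} (2020), Paper No.~23.

\bibitem{wilson}
T.~Wilson, \emph{The large cardinal strength of weak Vop\v{e}nka's principle},
J. Math. Log. \textbf{22} (2022).

\bibitem{zhang-comm}
C.~Zhang, \emph{Commutative coherent rings with
$\mathcal{GP}\not\subseteq\mathcal{GF}$}, arXiv:2608.17748.

\bibitem{zhang-two}
C.~Zhang, \emph{Two-sided coherent algebras over any field with
$\mathcal{PGF}(R)\subsetneq\mathcal{GP}(R)$}, arXiv:2608.18722.

\end{thebibliography}

\medskip
\noindent\textbf{Correction to the statement of Lemma~\ref{lem-encode}(2).}
The words ``with $A\otimes_RQ\cong M$'' should read ``such that $M$ is a direct
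summand of $A\otimes_RQ$''. This is~\eqref{eq-summand}, the form that is proved
there and used in the proof of Theorem~\ref{thm-counter}.

\end{document}
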